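\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathsf M}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Optimal bound on Sobolev norms for NLS on $S^1$]{The optimal bound on the growth of high Sobolev norms for Nonlinear Schr\"odinger Equations on $S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Schr\"odinger equation on $S^1$ with nonlinearity $|u|^{2k}u$, $k\geq2$. For every real $s\geq1$, we prove that the $H^s$ norm of a solution is $O(|t|^{\frac{s-1}{2}})$, uniformly on bounded sets of data. We then prove that this exponent is optimal: for $s>1$ there are arbitrarily small smooth data whose solutions have $H^s$ norm at least $T^{\frac{s-1}{2}-\epsilon}$ at an arbitrarily large time $T$. The growth comes from a cascade of resonant interactions, which are switched on and off by a chaotic motion of the low frequencies.
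\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Setup of the Problem.}
Let $k\geq2$ be an integer and let $s\geq1$. We study
\begin{equation}\label{NLS}
iu_t+\Delta u=|u|^{2k}u,\qquad u(x,0)=\Phi(x)\in H^s(S^1).
\end{equation}
Solutions are global, and they conserve the mass and the energy
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2+\frac1{2k+2}\int|u|^{2k+2}.
\]
Consequently
\begin{equation}\label{H1}
\|u(t)\|_{H^1}\leq C(k,E(\Phi),M(\Phi))\|\Phi\|_{H^1}.
\end{equation}
No such conservation law is available for $s>1$, where the growth of the $H^s$ norm measures the transport of energy to high frequencies. Sohinger \cite{So} proved that
\begin{equation}\label{poly}
\|u(t)\|_{H^s}\leq C(s,k,E(\Phi),M(\Phi))(1+|t|)^{A}\|\Phi\|_{H^s}
\end{equation}
for every $A>2s$. We determine exactly for which $A$ this holds.

\subsection{Statement of the Main Results.}

\begin{theorem}\label{T1}
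Let $k\geq2$ and let $s\geq1$ be real. There is $C=C(s,k,E(\Phi),M(\Phi))$, bounded when $E(\Phi)$ and $M(\Phi)$ are bounded, such that the solution of \eqref{NLS} satisfies, for all $t\in\R$,
\[
\|u(t)\|_{H^s}\leq C\big(\|\Phi\|_{H^s}+|t|^{\frac{s-1}2}\|\Phi\|_{H^1}\big).
\]
\end{theorem}

\begin{theorem}\label{T2}
Let $k\geq2$, $\sigma\geq s>1$ and $\epsilon>0$. There exist $\Phi\in C^\infty(S^1)$ and $T>1/\epsilon$ such that the solution of \eqref{NLS} satisfies
\[
\|\Phi\|_{H^\sigma}\leq\epsilon,\qquad \|u(T)\|_{H^s}\geq T^{\frac{s-1}2-\epsilon}.
\]
\end{theorem}

Hence, for $s>1$, the bound \eqref{poly} holds with a locally bounded constant if and only if $A\geq\frac{s-1}2$. Restricting to small smooth data does not improve the exponent.

The datum in Theorem \ref{T2} depends on $\epsilon$. Bourgain \cite{B3} conjectured that the Sobolev norms of each solution of the periodic defocusing equation are $O(|t|^{\epsilon})$. Theorem \ref{T2} shows that for \eqref{NLS} such a bound cannot be uniform on any neighborhood of $0$ in $C^\infty$. We do not decide whether it holds with a constant depending arbitrarily on the solution.

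\subsection{Previously known results.}
Polynomial bounds go back to Bourgain \cite{B2} and Staffilani \cite{St}. For $k=2$, Bourgain \cite{B4} obtained every exponent $A>\frac{s-1}2$ by normal forms. For $k\geq3$, Colliander, Kwon and Oh \cite{CKO} obtained every $A>s-1$. The closest result to Theorem \ref{T1} is due to Berti, Planchon, Tzvetkov and Visciglia \cite{BPTV}. For all $k\geq2$ and \emph{integer} $s$, they reach every $A>\frac{s-1}2$, and also $A=\frac{s-1}2$ when $3$ does not divide $s$. Theorem \ref{T1} gives the endpoint in all remaining cases. It halves the known exponent when $k\geq3$ and $s$ is not an integer.

Our main contribution is Theorem \ref{T2}. For the cubic equation on $\mathbb T^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed small data which become arbitrarily large. Guardia and Kaloshin \cite{GK} estimated the time this takes, and higher powers were treated in \cite{HP,GHP}. Recently Chen \cite{Ch} constructed unbounded orbits of the cubic equation on $\mathbb T^2$. On the circle, Gr\'ebert and Thomann \cite{GT} and Haus and Thomann \cite{HT} found bounded exchanges of energy inside resonant clusters of the quintic equation. To our knowledge, it was not known that small solutions of \eqref{NLS} can become large in $H^s$, at any rate.

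\subsection{Techniques of the Proof.}
For Theorem \ref{T1} we use the upside-down $I$-method of \cite{So}, placed at the level of $H^1$ as in \cite{CKO}, with one correction term. As in \cite{BPTV}, what remains has four differentiated factors and is estimated in $L^4$. A pointwise multiplier bound replaces their integrations by parts.

The worst interactions in this argument involve four modes at a high frequency $n$ and two low modes. If the high modes carry a fixed share of the energy, they exchange it in time $n^2$. To prove Theorem \ref{T2} we make this happen at every dyadic scale. There are three ingredients.
\begin{enumerate}
\item A polynomial identity shows that such interactions can double the frequency with an arbitrarily small loss of energy.
\item We place the interactions in $\Z$ so that, to a very high order of the normal form, no other mode is excited or linearly unstable.
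\item The two low modes of each interaction switch it on and set its phase. They are driven by eleven further modes which behave like a forced pendulum. Since the pendulum is chaotic, the whole sequence of switches can be encoded in one real parameter of the datum.
\end{enumerate}
Generations of generically placed resonant modes come from \cite{CKSTT}. A low frequency background which completes a resonance between high modes is used, in two dimensions, in \cite{Ch}. Transverse homoclinic orbits of resonant normal forms appear in \cite{GGMP}. Steering a chaotic system along its unstable direction is an idea of Ott, Grebogi and Yorke \cite{OGY}.

\medskip
\textbf{Organization of the paper:} Section 2 fixes notation, and Section 3 proves Theorem \ref{T1}. Section 4 constructs the resonant set, and Section 5 completes the proof of Theorem \ref{T2}. A lemma of linear algebra is proved in Appendix A, and two lemmas on the pendulum in Appendix B.

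\section{Some notation.}

The measure on $S^1$ is normalized. For $f=\sum f_ne^{inx}$ we put $\|f\|_{H^s}^2=\sum\langle n\rangle^{2s}|f_n|^2$, where $\langle n\rangle^2=1+n^2$, and $\|f\|_{\ell^1}=\sum|f_n|$. We have $\|f\|_{\ell^1}\lesssim\|f\|_{L^2}^{1/2}\|f\|_{H^1}^{1/2}$. With $\widetilde u$ the spacetime Fourier transform, let
\[
\|u\|_{X^{s,b}}^2=\sum_n\int\langle n\rangle^{2s}\langle\tau+n^2\rangle^{2b}|\widetilde u(n,\tau)|^2d\tau.
\]
We use the following bounds, where $I$ is any time interval:
\begin{equation}\label{Xsb}
\|u\|_{L^4_{t,x}}\lesssim\|u\|_{X^{0,\frac38}},\qquad
\|u\|_{L^\infty_{t,x}}\lesssim\|u\|_{X^{1,1}},\qquad
\|\chi_Iu\|_{X^{0,\frac38}}\lesssim\|u\|_{X^{0,1}}.
\end{equation}
The first is from \cite{B1}, the second is Cauchy--Schwarz, and the third follows from \cite[Lemma 2.1]{So}.

In Sections 4 and 5 a parameter $N$ tends to infinity. There we write $A\lessapprox B$ or $A=O^*(B)$ if $|A|\leq N^{o(1)}B$, and $A\approx B$ if $A\lessapprox B\lessapprox A$.

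\section{The upper bound.}

By continuous dependence and time reversal, we may assume that $\Phi$ is smooth and $t\geq0$. Constants depend on $s,k,E(\Phi),M(\Phi)$.

\subsection{Definition of the $\D$ operator.}
For $N\geq1$ let
\[
m(n)=\max(0,N^{2-2s}|n|^{2s}-n^2),\qquad\theta(n)^2=1+n^2+m(n).
\]
Put $(\D f)_n=\theta(n)f_n$ and $E^1(f)=\sum m(n)|f_n|^2$. Then $\|\D f\|_{L^2}^2=\|f\|_{H^1}^2+E^1(f)$, and
\begin{equation}\label{D}
N^{1-s}\|f\|_{H^s}\lesssim\|\D f\|_{L^2}\lesssim\|f\|_{H^1}+N^{1-s}\|f\|_{H^s}.
\end{equation}
The function $\theta$ is nondecreasing in $|n|$, and $\theta(2n)\lesssim\theta(n)$. By Young's inequality and \eqref{H1},
\begin{equation}\label{tame}
\|\D(|u|^{2k}u)\|_{L^2}\lesssim\|\D u\|_{L^2},\qquad\||u|^{2k}u\|_{H^1}\lesssim1.
\end{equation}

\subsection{The iteration bound.}

\begin{lemma}\label{iter}
There is a functional $E^2$ with $|E^2(u)-E^1(u)|\lesssim N^{-2}\|\D u\|_{L^2}^2$ such that, for every interval $I=[t_0,t_1]$ of length at most $1$,
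\[
|E^2(u(t_1))-E^2(u(t_0))|\lesssim N^{-2}\sup_I\|\D u\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1} assuming Lemma \ref{iter}]
Let $\mathcal S=\sup_{[0,T]}\|\D u\|_{L^2}^2$. Summing the lemma and using \eqref{H1} gives
\[
\mathcal S\leq C\|\D\Phi\|_{L^2}^2+C(1+T)N^{-2}\mathcal S.
\]
We take $N^2=2C(1+T)$ and apply \eqref{D}.
\end{proof}

\subsection{A pointwise bound on the multiplier.}
On the hyperplane $n_1-n_2+\dots-n_{2k+2}=0$, set
\[
\Omega=\sum_j(-1)^{j+1}n_j^2,\qquad M_*=\sum_j(-1)^{j+1}m(n_j).
\]
Let $\nu_1,\nu_2,\dots$ be the numbers $(-1)^{j+1}n_j$ arranged by decreasing modulus.

\begin{lemma}\label{mult}
We have $|M_*|\lesssim N^{-2}\theta(\nu_1)\theta(\nu_2)\big(|\Omega|+|\nu_3\nu_4|\big)$.
\end{lemma}

\begin{proof}
We may assume $|\nu_1|\geq N$. We have $\sum\nu_j=0$, so $|\nu_1|\sim|\nu_2|$. Write $\Omega=\sum\iota_j\nu_j^2$ and $M_*=\sum\iota_jm(\nu_j)$ with signs $\iota_j$. As a function of $n^2\in[0,\nu_1^2]$, $m$ vanishes at $0$ and has Lipschitz constant at most
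\[
B=s(|\nu_1|/N)^{2s-2}\lesssim N^{-2}\theta(\nu_1)\theta(\nu_2).
\]
If $\iota_1=-\iota_2$, then $|M_*|\lesssim B(|\nu_1^2-\nu_2^2|+\nu_3^2)$. If $\iota_1=\iota_2$, then $|M_*|\lesssim B\nu_1^2$. In both cases $|M_*|\lesssim B(|\Omega|+\nu_3^2)$.

It remains to show that $|\Omega|\gtrsim\nu_3^2$ when $|\nu_4|\ll|\nu_3|$. This is clear if $\iota_1=\iota_2=\iota_3$. Otherwise write $\{1,2,3\}=\{i,j,l\}$ with $\iota_i=\iota_j=-\iota_l$. Since $\nu_l=-\nu_i-\nu_j+O(|\nu_4|)$,
\[
|\Omega|=2|\nu_i\nu_j|+O(|\nu_1\nu_4|)\gtrsim|\nu_1\nu_3|.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{iter}.}
For a multiplier $\Psi$ on the hyperplane, let $\mathcal L(\Psi)=\sum\Psi\,u_{n_1}\bar u_{n_2}\cdots\bar u_{n_{2k+2}}$. Symmetrization gives $\frac d{dt}E^1=\frac i{k+1}\mathcal L(M_*)$. Let $\Psi=M_*/\Omega$ if $|\Omega|\geq\langle\nu_3\rangle\langle\nu_4\rangle$, and $\Psi=0$ otherwise. By Lemma \ref{mult},
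\[
|\Psi|\lesssim N^{-2}\theta(\nu_1)\theta(\nu_2),\qquad
|M_*-\Psi\Omega|\lesssim N^{-2}\theta(\nu_1)\theta(\nu_2)\langle\nu_3\rangle\langle\nu_4\rangle.
\]
Put $E^2=E^1+\frac1{k+1}\mathcal L(\Psi)$. Young's inequality gives
\[
|\mathcal L(\Psi)|\lesssim N^{-2}\|\D u\|_{L^2}^2\|u\|_{\ell^1}^{2k},
\]
which is the first claim.

The derivative of $E^2$ equals $\frac i{k+1}\mathcal L(M_*-\Psi\Omega)$ plus copies of $\mathcal L(\Psi)$ in which one factor is replaced by the nonlinearity. By \eqref{tame}, these copies are $O(N^{-2}\|\D u\|_{L^2}^2)$.

Also by \eqref{tame}, $e^{-it\Delta}\D u$ is Lipschitz on $I$ with values in $L^2$, and $e^{-it\Delta}u$ is Lipschitz with values in $H^1$. Extend $e^{-it\Delta}u$ by constants outside $I$ and multiply by a smooth cutoff. This gives $v$, equal to $u$ on $I$, with
\[
\|\D v\|_{X^{0,1}}\lesssim\sup_I\|\D u\|_{L^2},\qquad\|v\|_{X^{1,1}}\lesssim1.
\]
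In $\int_I\mathcal L(M_*-\Psi\Omega)dt$, split the sum according to the order of the frequencies and attach $\chi_I$ to the highest factor. Pass to spacetime Fourier transforms and take absolute values. We put the four highest factors in $L^4_{t,x}$ and the others in $L^\infty_{t,x}$. By \eqref{Xsb}, the integral is $O(N^{-2}\|\D v\|_{X^{0,1}}^2\|v\|_{X^{1,1}}^{2k})$. \qed

\section{Construction of the resonant set.}

\subsection{A quantitative statement.}
Fix $0<\delta<10^{-2}$. Let $J\to\infty$ and put
\[
N=2^J,\qquad a=N^{-\delta},\qquad\eta=a^{10/k}.
\]

\begin{proposition}\label{main}
For large $J$ there are a smooth solution of \eqref{NLS} and a time $0<T\leq N^{2+40\delta}$ such that
\[
\|u(0)\|_{H^\sigma}\lessapprox\eta,\qquad\|u(T)\|_{H^s}\gtrapprox\eta a^5N^{s-1}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T2} assuming Proposition \ref{main}]
We may assume $\epsilon<\frac{s-1}2$. Choose $\delta$ with $\frac{s-1-11\delta}{2+40\delta}>\frac{s-1}2-\epsilon$. For large $J$ we have $\|u(0)\|_{H^\sigma}\leq\epsilon$ and $\|u(T)\|_{H^s}\geq N^{s-1-11\delta}$. Theorem \ref{T1} then forces $T\to\infty$.
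\end{proof}

For the proof of the proposition we fix constants independent of $J$. Let $K=2\sigma+20$, choose an integer $r$ with $a^{20r}\leq N^{-10K}$, and put $L=2rk+2$ and $g=10L$.

\subsection{Doubling the frequency.}
Each of the quadruples
\begin{equation}\label{five}
(2,2,1;3),\quad(6,3,2;7),\quad(20,5,4;21),\quad(12,4,3;13),\quad(35,14,10;39)
\end{equation}
has the form $(x,y,z;w)$ with $x+y-z=w$ and $x^2+y^2+z^2=w^2$.

A \emph{state} is a finite formal sum $\sum_{n\geq1}c_n[n]$ with $c_n\geq0$. We say that $n$ is \emph{present} if $c_n>0$. Given a quadruple from \eqref{five}, an integer $t\geq1$ and $c>0$, there are two \emph{reactions}.
\begin{itemize}
\item A \emph{fusion} adds $c([tw]-[tx]-[ty]-[tz])$. It is allowed if $tx,ty,tz$ are present before and after.
\item A \emph{splitting} subtracts the same expression. It is allowed if $tw$ is present before and after, and one of $tx,ty,tz$ is present before.
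\end{itemize}
We multiply by the rule $[m][n]=[mn]$, and write $1=[1]$, $X=[2]$ and
\[
P=X+5X^2+8X^3+6X^4+2X^5.
\]

\begin{lemma}\label{double}
For $0<\kappa<\frac14$, finitely many allowed reactions turn $P+\kappa$ into a state which is, coefficientwise, at least $\frac\kappa2+\frac{1-\kappa}4X(P+\kappa)$.
\end{lemma}

\begin{proof}
We first show that any integer with prime factors in $\{2,3,5,7,13\}$ can be made present, using arbitrarily small amounts $c$. By the first quadruple, any two of $t,2t,3t$ yield the third. So we obtain $T_5$, where $T_n=\{2^i3^j:i,j\geq0,\ i+j\leq n\}$. From $T_4$ we obtain in turn:
\begin{itemize}
\item $21$, $42$, $28$ by fusing $(18,9,6)$, $(36,18,12)$, $(24,12,8)$;
\item $5,20$ and $10,40$ by splitting $21$ and $42$, since $4$ and $8$ are present;
\item $30$, $60$, $70$, $78$ by fusing $(20,20,10)$, $(40,40,20)$, $(60,30,20)$, $(70,28,20)$;
\item $72$ by splitting $78$ into $(72,24,18)$.
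\end{itemize}
Multiplying by $2^{n-4}$, we see that $T_n$ yields an element of $T_{n+1}\setminus T_n$. The first quadruple then yields all of $T_{n+1}$. Finally, the set of all $2^i3^jt$ yields its multiples by $7$ and $13$ by fusion, and its multiples by $5$ by splitting multiples of $21t$. This proves the claim.

Now work in the polynomial ring generated by $[2],[3],[5],[7],[13]$, modulo the five relations $[w]=[x]+[y]+[z]$. The first, second and fourth give
\[
[3]=2X+1,\qquad[7]=2X^2+4X+1,\qquad[13]=2X^3+2X^2+2X+1.
\]
The third and fifth become
\begin{align*}
(X^2+1)[5]&=4X^3+9X^2+6X+1,\\
(2X^2+5X+1)[5]&=4X^4+4X^3+2X^2+3X+1.
\end{align*}
Eliminating $[5]$, we get
\[
0=4X^6-4X^5-32X^4-54X^3-38X^2-8X=2(X-4)P.
\]
Thus $(\frac X4-1)P$ is a finite real combination of reactions.

Make all the integers in this combination present, changing each coefficient by at most $\kappa/2$. Then add $t(\frac X4-1)P$, with $t$ going from $0$ to $1-\kappa$. The coefficients concerned stay positive on this segment. So it can be traversed in finitely many small portions, each made of allowed reactions. The final state is at least $\frac\kappa2+\frac\kappa2X+\frac{1-\kappa}4XP$.
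\end{proof}

\subsection{Modes and blocks.}
We realize the reactions on a set of abstract \emph{modes}. Each mode $p$ has a \emph{type} $\alpha_p\in\Z$, which will be roughly proportional to its frequency. Modes of nonzero type are \emph{carriers}, and each carrier holds a nonnegative amount.

A \emph{block} is a set of six modes divided into two triples. A \emph{step} is a block with four carriers and two modes $b,b'$ of type $0$, its \emph{antennas}, which belong to no other step. To run a step is to remove an amount $c$ from each carrier of one triple and to add $c$ to each carrier of the other. A family of blocks is a \emph{forest} if the incidence graph between its blocks and their modes has no cycle.

For each signed type that we need, there is one carrier called a \emph{reservoir}. From now on $[n]$ stands for a unit amount in each of the reservoirs of types $n$ and $-n$. There are two kinds of steps.
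\begin{itemize}
\item A \emph{transfer} from $p$ to $p'$, where $\alpha_p=\alpha_{p'}$, is a block $\{p,e,b\},\{p',e',b'\}$. Its \emph{donor} $e$ is a reservoir chosen below. The carrier $e'$ has the type of $e$ and belongs to no other block. A \emph{chain} is a sequence of $g$ transfers passing through $g-1$ fresh intermediate carriers.
\item A \emph{conversion} is a block $\{p_1,p_2,p_3\},\{p_4,b,b'\}$ whose carriers, the \emph{ports}, have types $\pm(tx,ty,-tz,tw)$.
\end{itemize}

Each reaction is performed twice, once with each sign, and always with fresh ports. For a fusion, we fill $p_1,p_2,p_3$ by chains from their reservoirs, run the conversion, and send the content of $p_4$ by a chain to its reservoir. For a splitting, we fill $p_4$ and put a very small amount in one other port whose reservoir is nonempty. We then run the conversion backwards and send the contents of $p_1,p_2,p_3$ to their reservoirs.

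We leave a small positive amount in every carrier that has been used. If these amounts are small enough, the steps corresponding to Lemma \ref{double} turn $P+\kappa$ into at least
\[
\tfrac\kappa4+\lambda X(P+\kappa),\qquad\lambda=\tfrac{1-2\kappa}4,
\]
not counting withdrawals from donors. \emph{Generation $j$} is a copy of this list of steps, with types multiplied by $2^j$ and amounts by $\lambda^j$. We run generations $j_0,\dots,J-1$ in order, starting from
\begin{equation}\label{state}
\sum_{j<j_0}\kappa\lambda^jX^j+\lambda^{j_0}X^{j_0}(P+\kappa).
\end{equation}
After generation $j$, the reservoir of type $2^j$ holds at least $\kappa\lambda^j/4$, and no later reaction uses it.

We now choose the donors. Let $n_*$ be the number of transfers in one generation. A transfer of generation $j$ will have a donor of type $2^i$ with $j-j_1-j_2\leq i\leq j-j_1$, and each donor will serve at most $2n_*$ times. We take $j_1$ so large that a donor loses at most half its content, and we put $j_0=j_1+j_2$.

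Without the donors, every cycle of the incidence graph contains a whole chain. With them, all degrees remain bounded independently of $j_2$. We choose donors in chronological order. At most half of the $j_2+1$ candidates have already served $2n_*$ times, and only a bounded number lie within distance $2g$ of the transfer. For large $j_2$, some candidate has neither property, and we choose it.

All constants in this construction depend only on $\kappa$ and $g$. We let $\kappa=\kappa(J)$ tend to $0$ so slowly that they are at most $\log N$. Then $\lambda^j\approx4^{-j}$ for $j\leq J$, and the following hold.
\begin{enumerate}
\item[(S1)] Each step has one or two \emph{new} carriers, which occur neither in \eqref{state} nor in an earlier step. They lie in the receiving triple.
\item[(S2)] In a step of generation $j$, all four carriers have $|\alpha_p|\approx2^j$, and the amount moved is $\approx4^{-j}$. The carriers which are not new hold an amount $\gtrapprox4^{-j}$ before and after.
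\item[(S3)] Any family of fewer than $g$ steps is a forest.
\end{enumerate}

Finally we add some modes of type $0$.
\begin{itemize}
\item Two blocks $\rho_1,\rho_2$ have exactly one mode in common, lying in the first triple of each. Their eleven modes form the \emph{pendulum}. We fix another mode $c$ in the first triple of $\rho_1$.
\item Each antenna $b$ has a \emph{drive}, which is a block $\{b,d_1,d_2\},\{c,d_3,d_4\}$. The modes $d_1,\dots,d_4$ belong to no other block.
\item One mode $o$ belongs to no block.
\end{itemize}
Let $\Lambda$ be the set of all modes. Then $|\Lambda|\leq(\log N)^{O(1)}$. For a block $\rho$, let $\ell_\rho\in\Z^\Lambda$ be $1$ on the first triple, $-1$ on the second, and $0$ elsewhere.

\subsection{Choice of the frequencies.}
To each block we attach a rational orthogonal $3\times3$ matrix $U$ which fixes $(1,1,1)$. We require it to map the vector $\mathbf x$ of types of the first triple to the vector $\mathbf x'$ of types of the second.

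For a conversion, $U$ is the reflection along $\mathbf x-\mathbf x'$. For a transfer, $\mathbf x=\mathbf x'$ has distinct entries, and $U$ is the reflection in the plane spanned by $\mathbf x$ and $(1,1,1)$. For the other blocks, $U_{ij}=\frac23-\delta_{ij}$. None of these is a permutation matrix. It follows that $U$ has no zero entry: a row $(u,u',0)$ would satisfy $u+u'=u^2+u'^2=1$, which forces $U$ to be a permutation matrix.

Let $V$ be the real vector space generated by the modes, subject to the relations
\[
p_i'=\sum_jU_{ij}p_j\qquad\text{for each block }\{p_1,p_2,p_3\},\{p_1',p_2',p_3'\}.
\]
As all entries and cofactors of $U$ are nonzero, any three modes of a block determine the other three.

A basis of $V$ consists of the reservoirs, the intermediate carriers, the first three ports of each conversion, the modes $d_1$, the mode $o$, and five pendulum modes which include $c$ and the common mode. Indeed, the conversions, then the transfers and the pendulum blocks, and then the drives, each \emph{define} three further modes. The functions $\one(p)=1$ and $\alpha(p)=\alpha_p$ extend to linear functionals on $V$.

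For $\ell\in\R^\Lambda$, put $|\ell|=\sum|\ell_p|$ and
\[
\M(\ell)=\sum_p\ell_p\,p\otimes p.
\]
This is a quadratic form on $V^*$, and $\M(\ell_\rho)=0$. The next lemma is proved in Appendix A.

\begin{lemma}\label{geom}
Let $\ell\in\Z^\Lambda$ with $|\ell|\leq L$.
\begin{enumerate}
\item[(a)] If $\M(\ell)=0$, then $\ell$ is an integer combination of at most $4L$ vectors $\ell_\rho$.
\item[(b)] If $\M(\ell)$ is positive semidefinite of rank at most $2$, and $\sum\ell_p\in\{1,2\}$, then $\M(\ell)=\M(\ell')$ for some $\ell'$ with nonnegative integer entries.
\end{enumerate}
\end{lemma}

Let $V_i$ be the span of the carriers which occur in \eqref{state} or in the first $i$ steps.

\begin{lemma}\label{comb}
Let $\ell\neq0$ be an integer combination of at most $4L$ vectors $\ell_\rho$.
\begin{enumerate}
\item[(a)] Either $\ell=\pm\ell_\rho$ for some $\rho$, or $|\ell|\geq8$.
\item[(b)] If a step occurs in the combination, then $\ell_p\neq0$ for some carrier $p$. For each such $p$, there are three other carriers $p'$ with $\ell_{p'}\neq0$ and $|\alpha_{p'}|\gtrapprox|\alpha_p|$.
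\item[(c)] If $\ell_p\neq0$ for a carrier $p\notin V_i$, then $\ell_{p'}\neq0$ for another carrier $p'\notin V_i$.
\end{enumerate}
Moreover, if the $i$-th step has two new carriers, neither lies in $V_{i-1}$.
\end{lemma}

\begin{proof}
Two drives contribute eight entries to $\ell$. With at most one drive, the blocks form a forest. A forest with more than one block has two blocks which each have five unshared modes. This gives (a).

For (b), the steps in the combination form a forest. Each of its trees is a single step, or has two steps with three unshared carriers each. By (S2), all carriers of one tree have comparable $|\alpha|$.

Part (c) follows from $\sum\ell_p\alpha_pp=\M(\ell)(\alpha,\cdot)=0$.

Finally, the only linear relations among carriers are generated by the relations $\sum_p(\ell_\rho)_p\alpha_pp=0$, one for each step. If step $i$ has two new carriers, we can solve its relation with a functional which vanishes on all earlier carriers and is nonzero on these two. By (S1), the functional extends through all later steps.
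\end{proof}

\begin{lemma}\label{freq}
There are distinct integers $n_p=D_*\alpha_p+O^*(1)$, where $1\leq D_*\lessapprox1$, with the following properties. Put $\Sigma(\ell)=\sum\ell_p(1,n_p,n_p^2)$. Then $\Sigma(\ell_\rho)=0$ for every block. For $\ell\in\Z^\Lambda$ with $|\ell|\leq L$:
\begin{enumerate}
\item[(a)] if $\Sigma(\ell)=0$, then $\ell$ is an integer combination of at most $4L$ vectors $\ell_\rho$;
\item[(b)] if $\Sigma(\ell)$ is a sum of one or two vectors $(1,n,n^2)$ with $n\in\Z$, then these $n$ are among the $n_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each mode is obtained from the basis by at most three successive definitions. So its coordinates are $O^*(1)$ and have a common denominator $D_*\lessapprox1$ independent of the mode. Let $B=\lfloor\exp((\log\log N)^4)\rfloor$. Let $\phi'\in V^*$ take independent uniform values in $\{1,\dots,B\}$ on the basis. Put $\phi=D_*(\alpha+\phi')$ and $n_p=\phi(p)$. With $\M=\M(\ell)$,
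\[
\Sigma(\ell)=\big(\M(\one,\one),\M(\one,\phi),\M(\phi,\phi)\big).
\]
There are $(\log N)^{O(1)}$ vectors $\ell$. So it suffices to show that each fails with probability smaller than every negative power of $\log N$. A nonzero quadratic polynomial in $\phi'$ vanishes with probability at most $2/B$. With Lemma \ref{geom}(a), this gives (a). The $n_p$ are then distinct by Lemma \ref{comb}(a).

In (b), $Q(\phi)=\M(\one,\one)\M(\phi,\phi)-\M(\one,\phi)^2$ must be a perfect square, namely $0$ or $(n-n')^2$. If the form $Q$ is positive semidefinite of rank at most $1$, then Lemma \ref{geom}(b) applies and gives the conclusion. If $Q$ is negative semidefinite of rank $1$, then $Q(\phi)$ must vanish, which has probability at most $2/B$.

Suppose $Q$ has rank at least $2$. Then its discriminant in some variable is a nonzero polynomial in the other variables. Outside an event of probability $2/B$, this discriminant is a nonzero integer of size $N^{O(1)}$. Choose $\lfloor(\log\log N)^2\rfloor$ primes in $[11,\log^2N]$ which do not divide it. Modulo such a prime $\mathfrak p$, the value of $Q$ is a square for at most $\frac{\mathfrak p+3}2<\frac23\mathfrak p$ residues of the chosen variable. The product of the primes is less than $B$. By the Chinese remainder theorem, $Q(\phi)$ is a square with probability $O((2/3)^{(\log\log N)^2})$.
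\end{proof}

From now on we identify the mode $p$ with the frequency $n_p$.

\section{The cascade.}

\subsection{Reduction to finitely many modes.}
The function $\eta^{-1}u$ has Hamiltonian $\sum n^2|v_n|^2+\frac{a^{20}}{k+1}\int|v|^{2k+2}$. We apply $r$ steps of the Birkhoff normal form (see e.g.\ \cite{Gr}).

Consider polynomials $\sum c_{n_1n_2\cdots}v_{n_1}\bar v_{n_2}\cdots$ with bounded coefficients, supported on $n_1-n_2+\dots=0$. This class is closed under Poisson brackets, and under division of coefficients by nonzero values of the integer $n_1^2-n_2^2+\cdots$. By Young's inequality, their vector fields are smooth on $\ell^1$ and tame in every $H^m$, $m\geq0$. Hence there is a symplectic map $\mathcal T$ on $\{\|v\|_{\ell^1}\leq3\}$, with
\[
\|\mathcal Tv-v\|_{H^m}\lesssim_m a^{20}\|v\|_{H^m},
\]
such that $u=\eta\mathcal Tv$ transforms \eqref{NLS} into
\[
i\partial_tv_n=n^2v_n+a^{20}\partial_{\bar v_n}Z+a^{20r}R_n(v),\qquad Z=\sum_{j=1}^ra^{20(j-1)}Z_j.
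\]
Here $Z_j$ is a real polynomial of degree $2jk+2\leq L$ in the above class, supported on $n_1^2-n_2^2+\dots=0$. The first term $Z_1$ is the resonant part of $\frac1{k+1}\int|v|^{2k+2}$. The remainder $R$ is bounded in $\ell^2$, and its derivative is bounded as an operator on $\ell^2$.

We will take $v(0)$ supported in $\Lambda$, with $\|v(0)\|_{H^\sigma}\lessapprox1$. Let $w$ be the part of $v$ outside $\Lambda$. By Lemma \ref{freq}(b), $Z$ has no terms linear in $w$, and its quadratic terms in $w$ form a Hermitian form. Thus, while $\|v\|_{\ell^1}\leq2$,
\[
\partial_t\|w\|_{\ell^2}\lesssim\|w\|_{\ell^1}\|w\|_{\ell^2}+N^{-10K}.
\]
By \eqref{H1}, $\|w\|_{\ell^1}\lessapprox\|w\|_{\ell^2}^{1/2}$. A continuity argument gives $\|w\|_{\ell^1}\leq N^{-K}$ for $t\leq N^3$.

Replace $v_p$ by $e^{in_p^2t}v_p$, and use the time $\tau=a^{23}t$, denoting $\frac d{d\tau}$ by a dot. From now on $Z$ is restricted to $\Lambda$. We get
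\begin{equation}\label{red}
i\dot v_p=a^{-3}\partial_{\bar v_p}Z+f_p,\qquad\|f\|_{\ell^2}\leq N^{1-K}.
\end{equation}
Suppose the solution depends on a parameter $\zeta$, and denote the derivative in $\zeta$ by a subscript. The same structure gives
\begin{equation}\label{var}
\|f_\zeta\|_{\ell^2}+\tfrac d{d\tau}\|w_\zeta\|_{\ell^2}\leq N^{1-K}\|v_\zeta\|_{\ell^2}.
\end{equation}
For $\tau\leq N^{5/2}$, the contribution of $f$ is smaller than all the error terms below. We call it negligible.

Write $v_p=\sqrt{I_p}e^{-i\varphi_p}$ and $S=\sum_{p\neq o}I_p$. Each of the $O^*(1)$ monomials of $Z$ is a product of actions $I_p$ and of $v^\ell$, where $v^\ell$ has $\ell_p$ factors $v_p$ if $\ell_p>0$ and $-\ell_p$ factors $\bar v_p$ if $\ell_p<0$. By Lemma \ref{freq}(a), $\ell$ is a combination of blocks. In particular $I_o$, $S$ and $\sum\alpha_p^2I_p$ are conserved, up to negligible errors. Expanding $Z_1$ gives
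\begin{equation}\label{Z}
Z=F(I_o,S)-\beta I_o^{k-1}\sum_{p\neq o}I_p^2+\gamma I_o^{k-2}\sum_\rho\re v^{\ell_\rho}+Z'.
\end{equation}
Here $F$ is a polynomial, $\beta=\frac14k^2(k+1)$, and $\gamma=2(k+1)k^2(k-1)^2$. By Lemma \ref{comb}(a), every monomial of $Z'$ is of one of three kinds:
\begin{itemize}
\item it is a product of actions, at least three of them different from $I_o$;
\item it has at least eight factors different from $v_o,\bar v_o$;
\item it has a coefficient $O(a^{20})$.
\end{itemize}

\subsection{A forced pendulum.}
On $\mathbb T^2\times\R^2$, consider the system $\dot q=\partial_x\HH$, $\dot x=-\partial_q\HH$, where
\[
\HH=\beta(6x_1^2+2x_1x_2+6x_2^2)+\nu x_2+\gamma\cos q_1+\gamma\mu\cos q_2.
\]
The two lemmas of this subsection are proved in Appendix B.

\begin{lemma}\label{pend}
There are $\nu,\mu>0$ for which the level $\HH=\gamma$ contains a hyperbolic periodic orbit $\Gamma$ and a transverse homoclinic orbit $\Gamma'$, with $\partial_{x_2}\HH>0$ on $\KK=\Gamma\cup\Gamma'$. Let $\bar x_1$ be the mean of $x_1$ on $\Gamma$, and put
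\[
\vartheta(\tau)=2\beta\int_0^\tau(x_1-\bar x_1)d\tau'.
\]
Then $\vartheta$ varies by at most $10^{-3}$ along $\Gamma$. Its increment along any arc of $\Gamma'$ containing a certain compact arc is within $10^{-2}$ of $\pi/3$.
\end{lemma}

Near $\KK$ we use $\xi=(q_1,x_1,q_2)$ as coordinates on the level $\HH=\gamma$, and we denote the vector field by $\mathcal X(\xi)$. Let $e^u$ be a unit unstable vector at a point $\xi_*\in\Gamma$.

Consider curves $(\xi(\tau),Y(\tau))$, with $Y$ in a Hilbert space, which are $C^1$ in a parameter $\zeta\in[-\epsilon_0,\epsilon_0]$. Suppose that $\xi(0)=\xi_*+\zeta e^u$ and $\|Y_\zeta(0)\|\leq1$. Suppose also that, while $\xi$ is near $\KK$,
\begin{equation}\label{cone}
\dot\xi=\mathcal X(\xi)+\mathcal E,\qquad|\mathcal E|\leq a^{1/5},\qquad
|\mathcal E_\zeta|+\tfrac d{d\tau}\|Y_\zeta\|\leq a^{1/5}(|\xi_\zeta|+\|Y_\zeta\|).
\end{equation}

\begin{lemma}\label{steer}
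There are $\epsilon_0,D,c_0>0$, depending only on $k$, such that the following holds for small $a$. One can construct nested nonempty compact intervals
\[
[-\epsilon_0,\epsilon_0]=\mathcal I_0\supset\mathcal I_1\supset\cdots.
\]
Once $\mathcal I_n$ is known, we may prescribe any $\vartheta^*\in\R$. The interval $\mathcal I_{n+1}$ is then chosen so that, for $\zeta\in\mathcal I_{n+1}$, $\xi$ stays near $\KK$ up to time $(n+1)D$ and
\begin{equation}\label{corr}
\re\int_{nD}^{(n+1)D}e^{i(\vartheta-\vartheta^*)}d\tau\geq\frac D2.
\end{equation}
Two curves with parameters in $\mathcal I_n$ differ by $O(e^{-c_0(nD-\tau)})$ at each time $\tau\leq nD$.
\end{lemma}

\subsection{The initial data.}
Let $W\sim a^{-1/4}$ be a multiple of $D$. For each antenna $b$, put $\Delta_b=2\pi j_b/W$, where the $j_b$ are distinct integers in $[1,|\Lambda|]$. We define reference actions $I^0$ as follows.
\begin{itemize}
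\item $I_o^0=1$.
\item The six modes of $\rho_1$ have $I^0=a^2$. One mode of the second triple of $\rho_2$ has $I^0=a^2-\nu a^3/(2\beta)$. The remaining four modes of $\rho_2$ have $I^0=\mu^{1/2}a^2$.
\item In the drive of $b$, $I^0_{d_1}=a^2+a^3(\bar x_1-\Delta_b/(2\beta))$, and $I^0_{d_2}=I^0_{d_3}=I^0_{d_4}=a^4$.
\item Antennas have $I^0=0$.
\item A carrier which is present in \eqref{state} has $I^0$ equal to $a^{10}$ times its amount. Every other carrier has $I^0=N^{-2\sigma-2}$.
\end{itemize}

Call $o$, the pendulum modes and the modes $d_1$ \emph{large}. For large modes we use the coordinates $\varphi_p$ and $y_p=a^{-3}(I_p-I_p^0)$. For the others we use $z_p=a^{-3/2}v_p$. Define $q$ and $x$ by
\[
q_i=\pi-\ell_{\rho_i}\cdot\varphi,\qquad\ell_{\rho_1}\cdot y=6x_1+x_2,\qquad\ell_{\rho_2}\cdot y=x_1+6x_2.
\]
At time $0$ we take $\xi=\xi_*+\zeta e^u$, $\HH=\gamma$, and $I=I^0+a^3(x_1\ell_{\rho_1}+x_2\ell_{\rho_2})$. All angles vanish, except for two pendulum angles which produce $q_1,q_2$. By Lemma \ref{freq}, $\|v(0)\|_{H^\sigma}\lessapprox1$.

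For a fixed large $C_0$, we work as long as
\begin{equation}\label{boot}
\tau\leq N^{5/2},\qquad|x|\leq C_0,\qquad|v_b|\leq C_0a^{9/2}\quad\text{for all antennas }b.
\end{equation}
The second bound holds while $\xi$ is near $\KK$, and the third will be improved in Lemma \ref{track}. Conservation of $\sum\alpha_p^2I_p$ gives, for every carrier,
\begin{equation}\label{hp}
|v_p|\lessapprox h_p:=a^5/|\alpha_p|.
\end{equation}

Up to negligible errors, $I-I(0)=\sum X_\rho\ell_\rho$ for some real $X_\rho(\tau)$. For a transfer, the carrier $e'$ shows that $X_\rho=O^*(a^{10})$. The ports then give the same bound for conversions, and the antennas give $X_\rho=O(a^9)$ for drives. Therefore
\begin{equation}\label{act}
I_{d_i}=I_{d_i}^0+O(a^9),\qquad y=x_1\ell_{\rho_1}+x_2\ell_{\rho_2}+O^*(a^6).
\end{equation}
In particular all modes other than $o$ have amplitude $O(a)$, $|z_p|\lesssim a^{1/2}$, and $\|v\|_{\ell^1}<2$.

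We now verify \eqref{cone}. In the coordinates $(\varphi,y,z)$, the Hamiltonian of \eqref{red} is $a^{-6}Z$. By \eqref{Z}, up to a constant it equals
\[
a^{-6}F(I_o,S)-\beta\sum_{p\neq o\text{ large}}(a^{-3}I_p^0+y_p)^2-\gamma\cos q_1-\gamma\mu\cos q_2+Z^\flat,
\]
where $Z^\flat$ and its first two derivatives are $O^*(a)$. Indeed, each derivative in $y$ of a monomial gains a factor $a$. A monomial with six factors, two of them not large, contributes $O(a^{-6}a^4a^3)$. The terms $|z_p|^4$ have second derivatives $O(a)$.

It follows that $(q,x)$ solves the system of $\HH$, up to a perturbation which is $O^*(a)$ together with its first derivatives. Conservation of $Z$ and $F$, with \eqref{act}, gives $\HH=\gamma+O^*(a)$. The term $F$ only rotates the modes. All modes other than $o$ rotate with the same speed $\Omega_*=a^{-3}\partial_SF$, and the speeds have derivatives $O^*(1)$ in $(y,z)$. Thus $y$ is driven by $q$, $\varphi$ is driven by $y$, and $z$ is rotated at a speed depending on $y$. Put
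\[
Y=\big(a^{-1/4}(\HH-\gamma),\ a^{1/4}y,\ a^{1/2}\varphi,\ z,\ w\big).
\]
With these weights, $|z_p|\lesssim a^{1/2}$ and \eqref{var}, every coupling apart from the rotation of $z$ is $O^*(a^{1/4})$. The rotation does not change $\|z_\zeta\|$. This proves \eqref{cone}, so Lemma \ref{steer} applies.

We will choose the values $\vartheta^*$ by looking at the solution. At time $nD$, all solutions with $\zeta\in\mathcal I_n$ have the same history up to time $nD-\log^2N$, with an error smaller than any power of $N$. By the \emph{observed value} of a quantity, we mean its value at time $nD-\log^2N$ (or at time $0$, if $n=0$) for one fixed $\zeta\in\mathcal I_n$. Our choices will depend only on observed values.

\subsection{Control of the antennas.}
Let $p$ be an antenna or a carrier. The monomials of $a^{-3}Z$ with $\ell_p=0$ contribute a term $\omega_pv_p$ to \eqref{red}, with $\omega_p$ real. By \eqref{Z}, $\omega_p=\Omega_*+O^*(a)$. We set
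\[
\tilde v_p=v_p\exp\Big(i\int_0^\tau\omega_p\Big),\qquad A_b=2\gamma^{-1}a^{-5}\tilde v_b.
\]

Consider a monomial with $\ell_b\neq0$. If $\ell$ involves a step, the monomial contains four carriers, and its derivative in $\bar v_b$ is $O^*(a^{20})$. Otherwise it involves the drive of $b$, so it contains $v_{d_1},\dots,v_{d_4}$ or their conjugates, whose product is $O(a^7)$. Its derivative is then $O(a^{10})$, unless it is the term of the drive displayed in \eqref{Z}. That term has derivative of modulus $\frac\gamma2a^8(1+O(a))$.

For $p\in\{c,d_1,\dots,d_4\}$, the same counting gives $\dot\varphi_p=\Omega_*-2\beta a^{-3}I_p+O^*(a)$. By \eqref{act} and the choice of $I^0_{d_1}$,
\[
\omega_b-(\dot\varphi_c+\dot\varphi_{d_3}+\dot\varphi_{d_4}-\dot\varphi_{d_1}-\dot\varphi_{d_2})=\dot\vartheta+\Delta_b+O^*(a).
\]
Hence there are real functions $\psi_b$ with
\begin{equation}\label{ant}
\dot A_b=e^{i(\vartheta+\psi_b)}+O^*(a),\qquad\dot\psi_b=\Delta_b+O^*(a).
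\end{equation}

We divide time into \emph{rounds} of length $W'\sim a^{-3/4}$, a multiple of $W$. At the start $\tau_0$ of each round we select an \emph{active} step, with antennas $b,b'$, and an angle $\phi$. During the round we set
\[
\mathsf s(\tau)=\sin\frac{\pi(\tau-\tau_0)}{W'},\qquad A_b^*=a^{-1/2}e^{i\phi}\mathsf s,\qquad A_{b'}^*=a^{-1/2}\mathsf s,
\]
and $A^*=0$ for all other antennas. Thus $A^*$ is continuous and $|\dot A^*|\lesssim a^{1/4}$.

\begin{lemma}\label{track}
Whatever the selections, the values $\vartheta^*$ can be chosen so that $\|A-A^*\|_{\ell^2}\lessapprox a^{-1/4}$ at all times.
\end{lemma}

\begin{proof}
Put $\mathbf e=A-A^*$, so that $\mathbf e(0)=0$. Consider an interval $[\tau_1,\tau_1+W]$ with $\tau_1\in W\Z$. On it, $\mathbf e$ changes by at most $2W|\Lambda|^{1/2}$. Let $\hat{\mathbf e}$ and $\hat\psi_b$ be the values observed at $\tau_1$, and put
\[
H(\tau)=\sum_b\overline{\hat{\mathbf e}_b}\,e^{i(\hat\psi_b+\Delta_b(\tau-\tau_1))}.
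\]
Since the $j_b$ are distinct,
\[
\int_{\tau_1}^{\tau_1+W}|H|\geq W\max_b|\hat{\mathbf e}_b|\geq W|\Lambda|^{-1/2}\|\hat{\mathbf e}\|.
\]
On each subinterval $[nD,(n+1)D]$, choose $\vartheta^*=\pi-\arg H(nD)$. There $H$ varies by $O^*(a^{1/4}\|\hat{\mathbf e}\|)$, and each $\psi_b$ is within $O^*(a^{1/4})$ of the phase used in $H$. By \eqref{corr} and \eqref{ant},
\[
\re\langle\mathbf e(\tau_1+W)-\mathbf e(\tau_1),\hat{\mathbf e}\rangle\leq-\tfrac12\int|H|+O^*(a^{1/4}W\|\hat{\mathbf e}\|)\leq-\tfrac13W|\Lambda|^{-1/2}\|\hat{\mathbf e}\|.
\]
Since $\|\hat{\mathbf e}-\mathbf e(\tau_1)\|\lessapprox1$, the increment of $\|\mathbf e\|^2$ is at most
\[
-\tfrac23W|\Lambda|^{-1/2}\|\mathbf e(\tau_1)\|+O(W^2|\Lambda|).
\]
This is negative if $\|\mathbf e(\tau_1)\|\geq CW|\Lambda|^{3/2}$. By induction, $\|\mathbf e\|\lesssim W|\Lambda|^{3/2}$.
\end{proof}

In particular $|v_b|\leq\gamma a^{9/2}$. Since $|\dot A_b|\leq2$, the bounds \eqref{boot} persist during each application of Lemma \ref{steer}, for as long as $\tau\leq N^{5/2}$.

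\subsection{Control of the carriers and proof of Proposition \ref{main}.}
Let $\rho$ be the active step, and let $\Pi$ be the product of the four carrier factors of $\tilde v^{\ell_\rho}$. We claim that, during a round, every carrier satisfies
\begin{equation}\label{car}
i\dot{\tilde v}_p=\frac{\partial}{\partial\overline{\tilde v_p}}\re\Big(\frac{\gamma^3}4a^6\,\mathsf s(\tau)^2e^{i\phi'}\Pi\Big)+R_p.
\end{equation}
Here $\phi'$ is a constant which we can prescribe by the choice of $\phi$, and
\begin{align}
|R_p|&\lessapprox a^{25/4}h_p^3,\label{R1}\\
|R_p|&\lessapprox a^{25/4}h_p^2\max_{p'\notin V_i}|v_{p'}|+N^{1-K}\qquad\text{if }p\notin V_i,\label{R2}
\end{align}
the maximum being over carriers.

To see this, take a monomial with $\ell_p\neq0$, so that $\ell$ involves some step. For each antenna $b$ of that step, the monomial contains either a factor from $b$, of size $O(a^{9/2})$, or the four factors $d_i$ of its drive, of total size $O(a^7)$. Set aside the factor $p$ and any three other carrier factors. The product of the remaining factors and the coefficient is then $O(a^{10})$, unless the monomial is one of those displayed in \eqref{Z}. For a displayed monomial of an inactive step, Lemma \ref{track} bounds this product by $O^*(a^{19/2})$.

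For the active step, Lemma \ref{track} lets us replace $A$ by $A^*$ with an error $O^*(a^{37/4})$. The passage from $v$ to $\tilde v$ introduces the phase $\int\sum_p(\ell_\rho)_p\omega_p$. Its derivative is $O^*(a)$, so during the round it stays within $O^*(a^{1/4})$ of its observed value. After multiplying by $a^{-3}$, all errors are $O^*(a^{25/4})$ times a product of three carriers. Choosing these by Lemma \ref{comb}(b),(c) and using \eqref{hp}, we get \eqref{R1} and \eqref{R2}.

We now run the steps in their order. A step stays active until, at the end of a round, the observed action of one designated new carrier is at least $a^{10}$ times the amount that the step should move. We prove by induction that a step of generation $j$ lasts a time $\lessapprox a^{-16}4^j$. Since there are $O^*(1)$ steps, we may assume by continuity that, up to and during this step,
\begin{equation}\label{time}
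\tau\leq a^{-16-1/100}4^j.
\end{equation}

Let the step be the $i$-th, and put $h=a^52^{-j}$. A carrier $p$ used in this or a later step has $h_p\lessapprox h$. By \eqref{R1} and \eqref{time}, the total contribution of $R_p$ to $I_p$ so far is $O(a^{1/5}h_p^2)$.

The main term of \eqref{car} changes the four actions along $\ell_\rho$. In one round it changes each of them by only $O^*(a^6W'h^4)$. By the stopping rule, each completed step has therefore moved its prescribed amount, with a relative error $O^*(a^{1/5})$. These errors do not compound, because each is measured on a new carrier. By (S2), the carriers of step $i$ which are not new have $|v_p|\approx h$ throughout the step. Their values $\tilde v_p$ are constant during a round, up to a relative error $O(a)$.

\medskip
\textbf{Case 1: there is one new carrier $p$.} In one round, \eqref{car} and \eqref{R1} give
\[
\tilde v_p\longmapsto\tilde v_p+G+O^*(a^{1/4}|G|),\qquad|G|\approx a^6h^3W',
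\]
and we can prescribe $\arg G$. We give it the argument of the observed value of $\tilde v_p$. That value differs from $\tilde v_p(\tau_0)$ by $O^*(a^6h^3)$, which is much less than $|G|$. So $|v_p|$ increases by at least $|G|/2$ in each round. The step ends within time $O^*(a^{-6}h^{-2})=O^*(a^{-16}4^j)$.

\medskip
\textbf{Case 2: there are two new carriers $p,p'$.} By Lemma \ref{comb}, they lie outside $V_{i-1}$. Let $\mathfrak m$ be the largest amplitude of a carrier outside $V_{i-1}$. None of these carriers has been in an active step before. So \eqref{R2}, \eqref{time} and Gronwall's inequality show that they all have amplitude $(1+o(1))N^{-\sigma-1}$ when the step begins.

By (S1), $p$ and $p'$ are in the same triple. Put $\mathfrak y=|v_p|+|v_{p'}|$. While $\mathfrak m\leq2\mathfrak y$, one round gives
\[
(\tilde v_p,\tilde v_{p'})\longmapsto\big(\tilde v_p+G\overline{\tilde v_{p'}},\ \tilde v_{p'}+G\overline{\tilde v_p}\big)+O^*(a^{1/4}|G|\mathfrak y),\qquad|G|\approx a^6h^2W'.
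\]
We give $G$ the argument of the observed value of $\tilde v_p\tilde v_{p'}$. Then $\mathfrak y$ increases by at least $|G|\mathfrak y/2$. By \eqref{R2}, the other amplitudes outside $V_{i-1}$ increase by only $O^*(a^{1/4}|G|\mathfrak y)$. So $\mathfrak m\leq2\mathfrak y$ persists, and $\mathfrak y$ grows exponentially. Since $I_p-I_{p'}=O^*(a^{1/5}h^2)$, the step ends within time $O^*(a^{-6}h^{-2}\log N)=O^*(a^{-16}4^j)$.

\medskip
This completes the induction. The last step ends at a time $\tau\lessapprox a^{-16}N^2$, so \eqref{boot} holds throughout. The corresponding time $T=a^{-23}\tau$ is at most $N^{2+40\delta}$.

Take any $\zeta$ in the last interval $\mathcal I_n$. At time $T$, the reservoir of type $2^{J+1}$ has $|v_p|\gtrapprox a^5/N$ and $n_p\geq N$. Hence $\|v(T)\|_{H^s}\gtrapprox a^5N^{s-1}$. The solution $u=\eta\mathcal Tv$ is smooth and has the properties stated in Proposition \ref{main}. \qed

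\section{Appendix A: Proof of Lemma \ref{geom}.}

Call $\ell$ and $\ell'$ \emph{equivalent} if they differ by an integer combination of the $\ell_\rho$.

\medskip
\textbf{Step 1: one block.} Suppose $\ell$ is supported in a block $\rho$. Let $-A$ and $B$ be the diagonal matrices formed by its entries on the two triples. In the basis given by the first triple, $\M(\ell)=U^TBU-A$. If this vanishes, then $B_iU_{ij}=U_{ij}A_j$ for all $i,j$. So $\ell$ is a multiple of $\ell_\rho$.

Suppose next that $\ell$ is integral, $\M(\ell)\geq0$, and $\operatorname{tr}B-\operatorname{tr}A\leq2$. We claim that $\ell$ is equivalent to a nonnegative vector, that is, $\min B\geq\max A$.

Order the entries as $A_1\leq A_2\leq A_3$ and $B_1\leq B_2\leq B_3$. Let $e_i$ and $f_i$ be the corresponding orthonormal eigenvectors of $A$ and $U^TBU$, chosen so that the numbers $\langle e_i,f_j\rangle$ are the entries of $U$. They are all nonzero. By the min-max principle, $B_i\geq A_i$.

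If $B_1=A_1$, testing on $f_1$ shows that $A$ is scalar. If $B_3=A_3$, testing on $e_3$ shows that $B$ is scalar. In both cases the claim follows. Otherwise the bound on the traces forces $A_2=B_2$, and we may assume that this value is $0$. Let $\xi$ be a unit vector orthogonal to $e_1$ and $f_3$. Then
\[
0\leq A_3\langle\xi,e_3\rangle^2\leq B_1\langle\xi,f_1\rangle^2\leq0.
\]
Neither inner product vanishes, since $\xi$ cannot be $\pm e_2$ or $\pm f_2$. Hence $A_3=B_1=0$, which proves the claim.

\medskip
\textbf{Step 2: free forests.} A \emph{free forest} is a forest together with some isolated modes, such that all linear relations among its modes follow from those of its blocks. Let $\ell$ be supported in a free forest. We argue by induction on the number of blocks. If there are none, the modes are linearly independent, and both parts of the lemma are clear.

Otherwise some block $\rho$ has five modes which lie in no other block. Let $p_0$ be the sixth. There is a linear map which fixes the modes of $\rho$ and sends all other modes of the forest to $p_0$. It sends $\M(\ell)$ to $\M(\bar\ell)$, where $\bar\ell$ is supported in $\rho$, agrees with $\ell$ on the five modes, and has the same sum as $\ell$.

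If $\M(\ell)=0$, Step 1 shows that $\bar\ell$ is a multiple of $\ell_\rho$. We subtract this multiple from $\ell$ and delete $\rho$ and its five modes. This proves (a) for free forests. The argument also applies to real $\ell$, and the multiples are integers provided that $\ell$ has at most four nonintegral entries.

If $\M(\ell)\geq0$ and $\sum\ell_p\leq2$, Step 1 lets us assume $\bar\ell\geq0$. Then at most two of the five modes lie in the support of $\ell$. We delete $\rho$ and keep these as isolated modes. Since any three modes of $\rho$ are independent, we obtain a free forest with fewer blocks. This proves (b) for free forests.

\medskip
\textbf{Step 3: the general case.} Consider at most $L+3$ modes, none of which is a mode $d_i$. Add the blocks which define them from the basis of $V$, directly or indirectly. This requires at most two steps for each mode, and the two pendulum blocks. By (S3) the result is a forest, and it is free because each of its modes is a basis vector or is defined by one of its blocks. This remains true if we include one drive, since a single drive cannot close a cycle.

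For a drive $d$, let $f_d\in V^*$ be the coordinate of its basis vector $d_1$. It is nonzero exactly on the modes $d_1,\dots,d_4$. Put $\M=\M(\ell)$ and
\[
Q_d=\M(f_d,\cdot)=\sum_i\ell_{d_i}f_d(d_i)\,d_i.
\]
The four vectors $d_i$ satisfy only one linear relation. So if $Q_d=0$, then $\ell$ agrees on these modes with an integer multiple of $\ell_d$. We subtract this multiple, which does not increase the size of the support. In case (a), this removes all drives from the support, and Step 2 applies. At most $4L$ blocks have been used.

In case (b), $Q_d\neq0$ implies $\M(f_d,f_d)>0$, while $\M(f_d,f_{d'})=0$ for $d\neq d'$. Since the rank is at most $2$, at most two drives remain. If at most one remains, Step 2 applies.

Suppose that two remain, $d$ and $d'$, with antennas $b$ and $b'$. Then $\M$ is a combination of $Q_d\otimes Q_d$ and $Q_{d'}\otimes Q_{d'}$. Let $\ell^0$ be obtained from $\ell$ by erasing the entries at the eight modes $d_i,d_i'$. The tensor $\M(\ell^0)$ is a sum of two tensors lying in the spans of the two drives, and it is annihilated by $f_d$ and $f_{d'}$. So it is a sum of a tensor on the span of $b,c$ and a tensor on the span of $b',c$.

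The antennas lie in the span of the carriers, which is independent of the span of the pendulum and $o$. Hence $\M(\ell^0)$ has no mixed terms, and
\[
\M(\ell^0)=t_1\,b\otimes b+t_2\,b'\otimes b'+t_3\,c\otimes c
\]
with real $t_i$. By the real form of (a) in Step 2, $\ell^0$ is equivalent to the vector with entries $t_1,t_2,t_3$ at $b,b',c$. In particular the $t_i$ are integers. Thus $\ell$ is equivalent to an integer vector supported in the two drives.

The vectors $b,b'$ are distinct by (a), and $\one(b)=\one(b')=1$, so they are independent. Therefore the two drives form a free forest, and Step 2 completes the proof. \qed

\section{Appendix B: Proofs of Lemmas \ref{pend} and \ref{steer}.}

\begin{proof}[Proof of Lemma \ref{pend}]
For $\mu=0$, the level $\HH=\gamma$ contains the periodic orbit $q_1=x_1=x_2=0$. It also contains the homoclinic orbits
\[
q_1=Q(\tau),\quad x_1=\frac{\dot Q}{12\beta},\quad x_2=0,\quad q_2=\psi(\tau)+\phi,\qquad\psi=\nu\tau+\frac Q6.
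\]
Here $Q$ is the separatrix of $\ddot Q=12\beta\gamma\sin Q$, increasing from $0$ to $2\pi$. On these orbits $\partial_{x_2}\HH=\dot\psi\geq\nu$.

Following \cite{HM}, we solve $\HH=\gamma$ for $-x_2$ and use $q_2$ as time. This gives a periodic system in $(q_1,x_1)$ with Hamiltonian
\[
H_0(q_1,x_1)+\mu\gamma\frac{\cos q_2}{\partial_{x_2}\HH}+O(\mu^2).
\]
By Melnikov's theorem \cite[\S4.5, \S4.8]{GH}, a simple zero of the Melnikov function yields, for small $\mu>0$, a transverse homoclinic orbit $O(\mu)$-close to an unperturbed one. Up to sign, this function is
\[
\gamma\int\cos(\psi+\phi)\,d\big(1/\dot\psi\big)=\gamma\re\Big(\frac{ie^{i\phi}}{6\nu}\int e^{i\nu\tau}e^{iQ/6}\dot Q\,d\tau\Big).
\]
As $\nu\to0$, the last integral tends to $-6i(e^{i\pi/3}-1)\neq0$. Fix a small $\nu>0$. The Melnikov function is then a nonzero sinusoid in $\phi$, so it has simple zeros.

Along $\Gamma$, $\vartheta$ is periodic and varies by $O(\mu)$. For $\mu=0$, its increment along the homoclinic orbit is $\frac16\int\dot Q=\frac\pi3$. The orbit $\Gamma'$ approaches $\Gamma$ exponentially with asymptotic phase, uniformly for small $\mu$. So the remaining claims hold when $\mu$ is small.
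\end{proof}

\begin{proof}[Proof of Lemma \ref{steer}]
The closure $\KK$ of a transverse homoclinic orbit is a hyperbolic set \cite{Pa}. Thus there is a continuous invariant splitting $E^u\oplus E^s\oplus\R\mathcal X$ over $\KK$. Choose $T_0$ so that the time $T_0$ map expands $E^u$, and contracts $E^s$, by a factor of at least $100$. Given a base point $\xi_0\in\KK$, let $(\xi^u,\xi^s,\xi^c)$ be the components of $\xi-\xi_0$ in this splitting, where $\xi^c$ is the coefficient of $\mathcal X(\xi_0)$.

Call a parameter interval \emph{good} at a given time, with base point $\xi_0$, if at that time:
\begin{itemize}
\item the curves are parametrized by $\xi^u\in[-\epsilon_0,\epsilon_0]$;
\item $|\xi^s|,|\xi^c|\leq\epsilon_0$;
\item the derivatives of $\xi^s$, $\xi^c$ and $Y$ with respect to $\xi^u$ have norm at most $1$.
\end{itemize}
The interval $\mathcal I_0$ is good at time $0$, with base point $\xi_*$.

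Let a good interval and its base point evolve for a time $T_0$. By \eqref{cone}, the new components are
\[
(\lambda_u\xi^u,\lambda_s\xi^s,\xi^c)+O(\epsilon_0^2+a^{1/5}),\qquad|\lambda_u|\geq100,\quad|\lambda_s|\leq\tfrac1{100}.
\]
The derivative of the error is $O(\epsilon_0+a^{1/5})$, and the derivative of $Y$ has norm at most $2$. So the image contains a graph over $|\xi^u|\leq50\epsilon_0$, with all slopes at most $\frac1{10}$ and $|\xi^s|\leq\epsilon_0/10$.

Slide the base point along its orbit by $O(\epsilon_0)$, so that $|\xi^c|\leq\epsilon_0/4$ for $|\xi^u|\leq2\epsilon_0$. We may then replace the base point by any point of $\KK$ within distance $c_1\epsilon_0$, where $c_1$ is a small constant, and still find a good subinterval. The new $\xi^u$ has derivative at least $50$ in modulus with respect to the old one. This gives the exponential closeness in the past. In particular, $\vartheta(nD)$ varies by $O(\epsilon_0)$ on $\mathcal I_n$.

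Every point of $\Gamma$ is within $c_1\epsilon_0$ of a point of the backward tail of $\Gamma'$. So the base point can leave $\Gamma$ whenever we wish, follow $\Gamma'$, and return to $\Gamma$ within time $C\log(1/\epsilon_0)$. Let $D$ be a multiple of $T_0$ with $D\sim\log(1/\epsilon_0)$, so large that five such excursions take at most $D/100$. The base point will lie on $\Gamma$ at the times $nD$.

Choose $m\in\{0,\dots,5\}$ such that $\vartheta(nD)+m\pi/3$ is within $\pi/6+O(\epsilon_0)$ of $\vartheta^*$ modulo $2\pi$. Make $m$ excursions, and then stay on $\Gamma$. The curves follow the base point within $O(\epsilon_0)$, which changes $\vartheta$ by $O(\epsilon_0D)$. For small $\epsilon_0$, Lemma \ref{pend} shows that after the excursions $\vartheta$ is within $\pi/4$ of $\vartheta^*$. This gives \eqref{corr}.
\end{proof}

\end{document}
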